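\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ol}{\overline}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title[Pseudosplittings and percolation]{Pseudosplittings and uniqueness of percolation on one-ended groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the edges of a one-ended Cayley graph are deleted independently with small probability, does exactly one infinite component remain?
Benjamini and Schramm raised this question in 1996, and Babson and Benjamini gave a positive answer for finitely presented groups.
We give a positive answer for all finitely generated groups without infinite locally finite subgroups, and so for all torsion-free groups, as well as for all groups without non-abelian free subgroups.
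The main step is to relax the notion of a splitting over finite subgroups and to find maximal splittings of the relaxed kind.
\end{abstract}
\maketitle

\section{Introduction}

In Bernoulli percolation with parameter $p$ on a graph $G$, every edge is open with probability $p$ and closed otherwise, independently of the other edges.
The components formed by the open edges are the clusters, and $p_u(G)$ is the infimum of those $p$ for which there is almost surely exactly one infinite cluster.
A Cayley graph with more than one end has $p_u=1$.
Benjamini and Schramm \cite[Question~3]{BS} asked whether, conversely, $p_u<1$ for transitive graphs with one end.

For Cayley graphs, this is known if the group is finitely presented \cite{BB} or amenable \cite{BK,DGRSY}.
It is also known for Kazhdan groups and for wreath products \cite{LS}, and for non-amenable groups with an amenable normal subgroup of exponential growth it follows from \cite{HP}.
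To our knowledge it has not been known for torsion-free groups, nor for torsion groups.

Two infinite clusters in a one-ended graph are separated by an infinite bond, that is, an infinite minimal cut, all of whose edges are closed.
In a finitely presented group the edges of a bond are linked to each other by cycles of bounded length \cite{BB,Timar}.
So there are only exponentially many ways in which a bond can begin, and a union bound finishes the proof.
Without a finite presentation, bonds can fall into pieces that are far apart \cite{Timar}.
The finite bonds surrounding a vertex can still be counted \cite{EST}, but that count does not apply to infinite bonds.

The difficulty is visible in the daisies of flower theory \cite{CW,EH}.
In a daisy, the graph consists of petals that are glued together cyclically along cutpoints of a fixed size.
Any two cutpoints give a separation, whereas a single one only looks like a separator from nearby.
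If there are very many petals, then one closed cutpoint is very likely to find a second one, and no union bound in terms of the size of the cut can succeed.
Thus we need to rule out small edge sets that behave like cuts up to a very large scale without being cuts.

Our plan for this resembles the one by which Elm and Heine \cite{EH} obtain maximal flowers in infinite spaces.
They relax flowers to pseudoflowers, show that a separation crossing a petal can be used to subdivide that petal, and take limits of chains to obtain a pseudoflower that cannot be subdivided.
They then deduce, under suitable assumptions, that such a pseudoflower also displays as much as possible.
We use none of their theorems, but carry out similar steps for decompositions that are invariant under a group.
On the algebraic side, the closest earlier result is Scott's lemma \cite{Scott}, in the form given to it by Delzant \cite{Swarup}: for a finitely generated group, not being a free product is a consequence of finitely many relations.
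We need a version for splittings over finite subgroups of unbounded order, and its proof draws on the work of Linnell \cite{Linnell} and Dunwoody \cite{Folding} on accessibility.

In this paper we introduce pseudosplittings of a finitely generated group $\Gamma$.
If $\Gamma$ has no infinite locally finite subgroup, we show that maximal pseudosplittings exist (Theorem~\ref{maximal}), and that for one-ended $\Gamma$ finitely many relations force every pseudosplitting to be trivial (Theorem~\ref{robust}).
It follows that any $m$ edges of an infinite bond are linked to a further edge of it by a closed walk of length $O(m^4)$, and this turns out to be enough for a union bound.
We conclude that $p_u<1$ for every Cayley graph of a one-ended group without infinite locally finite subgroups (Theorem~\ref{main}), which settles the question of Benjamini and Schramm for torsion-free groups.
Finally we obtain the same conclusion for one-ended groups that have no non-abelian free subgroup, or no non-trivial action on an $\mathbb{R}$-tree with amenable arc stabilisers (Theorem~\ref{mainfree}).
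We do not decide the question for the remaining groups, or for transitive graphs that are not Cayley graphs.

\section{Tools and terminology}

\subsection{Cayley graphs, bonds and percolation}

For the whole paper, $\Gamma$ is an infinite group, $S=S^{-1}$ is a finite generating set with $1\notin S$, and $G$ is the Cayley graph, with edges $\{g,gs\}$.
A \emph{dart} is a pair $(g,s)\in\Gamma\times S$.
It has \emph{tail} $g$, \emph{head} $gs$ and \emph{reverse} $(gs,s^{-1})$.
Left multiplication is a free action of $\Gamma$ on the darts.

For a set $A$ of darts and a walk $W$, let $\langle A,W\rangle$ be the number of steps of $W$ that lie in $A$ minus the number of steps whose reverse lies in $A$.
If $X$ and $\Gamma\setminus X$ are non-empty and induce connected subgraphs, then the set of darts from $X$ to $\Gamma\setminus X$ is a \emph{bond}.

\begin{lem}\label{bond}
Let $A$ be a non-empty proper subset of a bond $B$.
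Then there is a closed walk $W$ with $\langle A,W\rangle\neq0$, and every such walk uses a dart of $B\setminus A$ or its reverse.
\end{lem}
\begin{proof}
As both sides of $B$ are connected, some closed walk crosses $B$ exactly twice, once in $A$ and once outside $A$.
The second statement holds because $\langle B,W\rangle=0$ for all closed walks $W$.
\end{proof}

Besides bond percolation, described in the introduction, we consider site percolation, in which the vertices are open or closed.
The following facts hold for both.
For the first, note that one-ended groups have superlinear growth.

\begin{thm}[\cite{DGRSY}; \cite{BK}, see {\cite[Chapter~7]{LP}}]\label{perc}
If $\Gamma$ is one-ended, then for all $p$ sufficiently close to $1$ there is almost surely an infinite cluster.
If $\Gamma$ is amenable, then for all $p$ there is almost surely at most one.
\end{thm}

\subsection{Groups acting on trees}

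We refer to \cite{DD,Serre} for Bass--Serre theory.
For a group $\Delta$, a \emph{$\Delta$-tree} is a tree on which $\Delta$ acts without inversions and with finitely many orbits of edges.
The stabiliser of a vertex or edge $x$ is $\Delta_x$.
An element or subgroup is \emph{elliptic} if it fixes a vertex.
A subgroup with a finite orbit is elliptic.

\begin{lem}[{\cite[I.5.4 and I.6.5]{Serre}}]\label{serre}
Let $T$ be a $\Delta$-tree.
\begin{enumerate}
\item If a normal subgroup $K$ is generated by elliptic elements, then $T/K$ is a $\Delta$-tree, in which the image of $x$ has stabiliser $\Delta_xK$.
\item If $g_1,\dots,g_n$ and all $g_ig_j$ are elliptic, then so is $\langle g_1,\dots,g_n\rangle$.
\end{enumerate}
\end{lem}

A $\Delta$-tree $\hat T$ \emph{refines} $T$ if $T$ arises from $\hat T$ by contracting some orbits of edges.
Suppose that we are given, equivariantly for all vertices $v$ of $T$, a $\Delta_v$-tree $Y_v$ in which the stabilisers of the edges at $v$ are elliptic.
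Then we obtain a refinement of $T$ by \emph{blowing up}: replace every $v$ by $Y_v$ and attach, equivariantly, every edge $e$ at $v$ to a vertex of $Y_v$ fixed by $\Delta_e$ (compare \cite[Proposition~2.2]{GL}).

An edge $e=uv$ is \emph{compressible} if $u$ and $v$ lie in different orbits and $\Delta_e$ equals $\Delta_u$ or $\Delta_v$.
A $\Delta$-tree without such edges is \emph{reduced}.
Every $\Delta$-tree can be made reduced by successively contracting orbits of compressible edges, and this neither changes the elliptic subgroups nor creates new stabilisers.
A reduced tree has no proper invariant subtree, and it stays reduced when orbits of edges are contracted.
If $\Delta$ is finitely generated and some reduced $\Delta$-tree has an edge with finite stabiliser, then $\Delta$ has more than one end.

We need three results on accessibility.
A group is \emph{locally finite} if all its finitely generated subgroups are finite.

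\begin{thm}[Dunwoody]\label{dunwoody}
Let $\Delta$ be a group generated by $n$ elements.
\begin{enumerate}
\item \cite{Access} If $\Delta$ is finitely presented, then there is a $\Delta$-tree with finite edge stabilisers whose vertex stabilisers are finitely generated and have at most one end.
\item \cite[Theorem~2.3]{Folding} Every reduced $\Delta$-tree with finite edge stabilisers satisfies $\sum_e1/|\Delta_e|\leq n$, where $e$ runs through representatives of the orbits of edges.
\item \cite[Theorem~4.5]{Folding} If there is a sequence of reduced $\Delta$-trees with finite edge stabilisers, each refining the previous one, whose numbers of orbits of edges tend to infinity, then $\Delta$ has an infinite locally finite subgroup.
\end{enumerate}
\end{thm}

We will use the third statement in the following form.
The translation is routine and is given in the appendix.

\begin{lem}\label{process}
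Let $\Delta$ be finitely generated, and let $U_0,U_1,\dots$ be $\Delta$-trees with finite edge stabilisers, each refining the previous one.
If for every $n$ some vertex stabiliser of $U_n$ is not elliptic in $U_{n+1}$, then $\Delta$ has an infinite locally finite subgroup.
\end{lem}

\subsection{Cocycles and dimension}

Let $F$ be the free group on the set $S$, let $\pi\colon F\to\Gamma$ be the natural map, and let $N$ be its kernel.
The elements of $N$ are the \emph{relations}.
The group $F$ acts on complex functions on $\Gamma$ by $(g\cdot\varphi)(u)=\varphi(u\pi(g))$, and likewise for other quotients of $F$.
A \emph{cocycle} is a map $d$ from $F$ to an $F$-module with $d(gh)=d(g)+g\cdot d(h)$.
Its values on $S$ can be chosen freely and determine it, so we identify the cocycles $F\to\ell^2\Gamma$ with the elements of $(\ell^2\Gamma)^S$.
For fixed $g\in F$ the map $d\mapsto d(g)$ is bounded.

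The action of $F$ on $\ell^2\Gamma$ commutes with left translations, and $\dim$ denotes von Neumann dimension with respect to these \cite[Section~1.1]{Lueck}.
We use three of its properties.
Nested closed invariant subspaces of equal finite dimension are equal.
For a bounded operator commuting with left translations, the dimensions of the kernel and of the closure of the image add up to that of the domain.
For $H\leq F$, the space $(\ell^2\Gamma)^H$ of vectors fixed by $H$ has dimension $1/|\pi(H)|$, where $1/\infty=0$.

\section{Pseudosplittings}

A splitting of $\Gamma$ over finite subgroups can be viewed as an $F$-tree on which all relations act trivially.
We relax this by imposing only some of the relations.

\begin{defn}
A \emph{pseudosplitting} of $\Gamma$ is an $F$-tree $T$ such that $\pi(F_e)$ is finite for every edge $e$.
The \emph{order} of $e$ is $|\pi(F_e)|$.
We say that $T$ \emph{respects} a set $R\subseteq N$ if every element of $R$ is elliptic in $T$, and that $T$ is \emph{finitary} if all its vertex and edge stabilisers are finitely generated.
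\end{defn}

The group $\Gamma$ acts on the graph $T/N$ with finite edge stabilisers.
This graph may have cycles, and the edges of such a cycle are our counterpart of the cutpoints of a daisy.

\subsection{Basic properties}

For a pseudosplitting $T$, let $K_T$ be the normal subgroup of $F$ generated by the relations that are elliptic in $T$.
By Lemma~\ref{serre}, $\ol T:=T/K_T$ is again a pseudosplitting.
As $F_x\cap K_T=F_x\cap N$ for all vertices and edges $x$, the stabilisers of the action of $F/K_T$ on $\ol T$ embed in $\Gamma$.
In particular its edge stabilisers are finite.

\begin{defn}
A pseudosplitting $T$ is \emph{trivial} if $F$ is elliptic in $\ol T$.
It \emph{dominates} a pseudosplitting $T'$, written $T\succcurlyeq T'$, if every vertex stabiliser of $T$ is elliptic in $\ol{T'}$.
We call $\Gamma$ \emph{robust} (with respect to $S$) if there is a finite set $R\subseteq N$ such that every pseudosplitting respecting $R$ is trivial.
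\end{defn}

Every pseudosplitting that refines $T$ dominates $T$.
A finitely presented one-ended group is robust, since $K_T=N$ whenever $T$ respects a set of defining relations.

\begin{lem}\label{dominate}
If $T\succcurlyeq T'$, then $K_T\subseteq K_{T'}$ and there is an equivariant map $V(\ol T)\to V(\ol{T'})$.
In particular $\succcurlyeq$ is transitive, and a pseudosplitting dominating a non-trivial one is non-trivial.
\end{lem}
\begin{proof}
A relation that is elliptic in $T$ is elliptic in $\ol{T'}$.
So for some vertex $v'$ of $T'$ it lies in $N\cap F_{v'}K_{T'}=K_{T'}$.
Hence $K_T$ acts trivially on $\ol{T'}$, and the vertex stabilisers $F_vK_T$ of $\ol T$ are elliptic in $\ol{T'}$.
The map can now be defined orbit by orbit.
\end{proof}

The next proof uses the standard construction of geometric trees, as in \cite{GabLev}.

\begin{lem}\label{finitary}
If a pseudosplitting $T$ respects a finite set $R$, then it is dominated by a finitary pseudosplitting that respects $R$.
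\end{lem}
\begin{proof}
Choose a vertex $v_0$ of $T$ and, for every $w\in R$, a vertex $v_w$ fixed by $w$.
Let $Y$ be a finite subtree containing $v_0$, all $sv_0$ with $s\in S$, and the images of each $v_w$ under all terminal subwords of $w$.
Obtain $T^0$ from $F\times Y$ by identifying $(gs,x)$ with $(g,sx)$ whenever $s\in S$ and both $x$ and $sx$ are vertices or edges of $Y$.
The copies of $Y$ are glued along non-empty subtrees in the pattern of the Cayley tree of $F$, so $T^0$ is a tree.
The group $F$ acts on the first coordinate, and $(g,x)\mapsto gx$ is an equivariant map to $T$ that sends edges to edges.
So $T^0$ is a pseudosplitting and dominates $T$.

A reduced word $g$ fixes $(1,x)$ if and only if $gx=x$ and all terminal subwords of $g$ map $x$ into $Y$.
Thus $T^0$ respects $R$.
Moreover, these words correspond to the reduced closed walks at $x$ in the finite graph that has the vertices and edges of $Y$ as its nodes and an edge labelled $s$ from $y$ to $sy$ whenever both lie in $Y$.
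So they form a finitely generated group.
\end{proof}

\subsection{Cocycles displayed by a pseudosplitting}

We now measure how much a pseudosplitting displays.
The use of von Neumann algebras for such a purpose goes back to Linnell \cite{Linnell}.

For a pseudosplitting $T$, let $\mathcal{A}(T)$ be the space of those maps $f\colon V(T)\to\ell^2\Gamma$ for which
\[
d_f(g):=f(gv)-g\cdot f(v)
\]
is independent of $v$ for every $g\in F$.
Each $d_f$ is a cocycle.
Let $\cD(T)$ be the closure of $\{d_f: f\in\mathcal{A}(T)\}$ in $(\ell^2\Gamma)^S$.
Its elements are the cocycles \emph{displayed} by $T$.

\begin{lem}\label{display}
Let $T$ and $T'$ be pseudosplittings.
\begin{enumerate}
\item If there is an equivariant map $V(T)\to V(T')$, then $\cD(T')\subseteq\cD(T)$.
\item All elements of $\cD(T)$ vanish on all relations that are elliptic in $T$.
\item With sums over representatives of the orbits of edges and of vertices,
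\[
\dim\cD(T)=1+\sum_e\frac1{|\pi(F_e)|}-\sum_v\frac1{|\pi(F_v)|}.
\]
\item If all elements of $\cD(T)$ vanish on $N$, then $T/N$ is a tree.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), compose the elements of $\mathcal{A}(T')$ with the given map.
For (2), if $w\in N$ fixes $v$, then $d_f(w)=f(v)-f(v)=0$.

Orient the edges of $T$ equivariantly.
A map $f$ lies in $\mathcal{A}(T)$ if and only if its increments along the edges form an equivariant function.
As $T$ is a tree, recording the value at one vertex and the increments along the representative edges identifies $\mathcal{A}(T)$ with $\ell^2\Gamma\oplus\bigoplus_e(\ell^2\Gamma)^{F_e}$.
The operator $f\mapsto d_f$ is bounded and commutes with left translations.
Its kernel consists of the equivariant maps, so it is isomorphic to $\bigoplus_v(\ell^2\Gamma)^{F_v}$.
This proves (3).

For (4), suppose that $T/N$ has a cycle, possibly of length $1$ or $2$.
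Lift it to a path from a vertex $v$ to $wv$, where $w\in N$, and let $e$ be an edge of this path.
Let $\xi$ be the indicator function of $\pi(F_e)$.
Choose $f\in\mathcal{A}(T)$ with increment $g\cdot\xi$ along each edge $ge$ and increment $0$ along all other edges.
If $ge$ and $he$ have distinct images in $T/N$, then $g\cdot\xi$ and $h\cdot\xi$ have disjoint supports.
Hence $d_f(w)=f(wv)-f(v)\neq0$.
\end{proof}

\section{Extending pseudosplittings}

Two pseudosplittings may be incompatible, because an edge stabiliser of one need not be elliptic in the other.
This cannot happen if the first is finitary and the second respects enough relations, and then the second can be used to subdivide the vertices of the first.

\begin{lem}\label{extend}
Let $T$ be a finitary pseudosplitting respecting a finite set $R$.
Then there is a finite set $R'$ with $R\subseteq R'\subseteq N$ such that every pseudosplitting $T'$ respecting $R'$ is dominated by a finitary pseudosplitting that refines $T$ and respects $R$.
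\end{lem}
\begin{proof}
For every edge $e$ of $T$, the group $N\cap F_e$ has finite index in $F_e$ and is thus finitely generated.
Obtain $R'$ from $R$ by adding, for one edge $e$ of each orbit, finitely many generators of $N\cap F_e$ and their pairwise products.

Let $T'$ respect $R'$.
By Lemmas~\ref{dominate} and~\ref{finitary} we may assume that $T'$ is finitary.
By Lemma~\ref{serre}(2), all the groups $N\cap F_e$ are elliptic in $T'$.
So each $F_e$ has a finite orbit in $T'$ and is elliptic as well.

For every vertex $v$ of $T$ choose, equivariantly, a subtree $Y_v$ of $T'$ that is the convex hull of the $F_v$-orbit of a vertex.
As $F_v$ is finitely generated, $Y_v$ is an $F_v$-tree.
A subgroup of $F_v$ that fixes a vertex of $T'$ also fixes the nearest vertex of $Y_v$.
So we can blow up $T$ with the trees $Y_v$, and the resulting refinement $\hat T$ respects $R$.

The old edges keep their stabilisers.
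Every vertex or new edge of $\hat T$ has stabiliser $F_v\cap F_x$, where $x$ is the corresponding vertex or edge of $T'$.
Thus $\hat T$ is a pseudosplitting and dominates $T'$.
It is finitary because the intersection of two finitely generated subgroups of a free group is finitely generated \cite{Howson}.
\end{proof}

\section{Maximal pseudosplittings}

\subsection{Chains of refinements}

The trees in a chain of pseudosplittings are splittings of different groups $F/K_T$.
We construct one limit group that all of them split over finite subgroups.

\begin{lem}\label{chain}
Let $T_0,T_1,\dots$ be pseudosplittings such that, for all $n$, $T_{n+1}$ refines $T_n$ and is not dominated by $T_n$.
Then $\Gamma$ has an infinite locally finite subgroup.
\end{lem}
\begin{proof}
Let $K^0$ be generated by the groups $N\cap F_e$, for all edges $e$ of all the $T_n$.
Let $K^{j+1}$ be generated by the relations that have a positive power in $K^j$, and let $K=\bigcup_jK^j$.
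These groups are normal in $F$, and $N/K$ is torsion-free.

Fix $n$.
We claim that every $K^j$ is generated by elements that are elliptic in $T_n$.
This holds for $j=0$, because every edge of every $T_m$ either is an edge of $T_n$ or is contracted to a vertex of $T_n$.
Suppose it holds for $j$, and let $w$ be one of the given generators of $K^{j+1}$.
Then $w$ acts with finite order on the tree $T_n/K^j$, so it fixes a vertex there.
Hence $w$ is the product of an element that is elliptic in $T_n$ and an element of $K^j$, and both factors lie in $K^{j+1}$.
The claim follows.

So $K\subseteq K_{T_n}$, and $U_n:=T_n/K$ is an $F/K$-tree.
Its edge stabilisers are finite by the choice of $K^0$, and $U_{n+1}$ refines $U_n$.
Some vertex stabiliser of $T_n$ is not elliptic in $\ol{T_{n+1}}$, which is a quotient of $U_{n+1}$, so it is not elliptic in $U_{n+1}$.
By Lemma~\ref{process}, $F/K$ has an infinite locally finite subgroup.
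As $N/K$ is torsion-free, this subgroup embeds in $\Gamma$.
\end{proof}

A pseudosplitting that is maximal with respect to refinement dominates all pseudosplittings that respect enough relations:

\begin{thm}\label{maximal}
Suppose that $\Gamma$ has no infinite locally finite subgroup, and let $T$ be a pseudosplitting respecting a finite set $R$.
Then there are a pseudosplitting $T^*\succcurlyeq T$ respecting $R$ and a finite set $R'$ with $R\subseteq R'\subseteq N$ such that $T^*$ dominates every pseudosplitting respecting $R'$.
\end{thm}
\begin{proof}
By Lemma~\ref{finitary} we may assume that $T$ is finitary.
As long as possible, pass to a finitary pseudosplitting that respects $R$, refines the current one and is not dominated by it.
By Lemma~\ref{chain} this ends with some $T^*$.
Let $R'$ be given by Lemma~\ref{extend} for $T^*$.
If $T'$ respects $R'$ and $\hat T$ is the refinement from that lemma, then $T^*\succcurlyeq\hat T\succcurlyeq T'$.
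\end{proof}

\subsection{Imposing more relations}

For the next lemma, let $\Gamma$ be one-ended and let $T_1\succcurlyeq T_2\succcurlyeq\cdots$ be non-trivial pseudosplittings with $\bigcup_iK_{T_i}=N$.
Let $U_i$ be a reduced tree obtained from $\ol{T_i}$ by contracting compressible edges.
Each $U_i$ has an edge, and the stabilisers of the action of $F/K_{T_i}$ on $U_i$ embed in $\Gamma$.
By Lemma~\ref{dominate} there are equivariant maps $\phi_i\colon V(U_i)\to V(U_{i+1})$.
For an edge $e=uv$ of $U_i$, the group $F_e$ fixes the path from $\phi_i(u)$ to $\phi_i(v)$, which we call the \emph{path of $e$}.

\begin{lem}\label{orders}
For every $M\in\mathbb{N}$ and all sufficiently large $i$, all edges of $U_i$ have order greater than $M$.
\end{lem}
\begin{proof}
Obtain $U_i^M$ from $U_i$ by contracting all edges of order greater than $M$.
The path of such an edge consists of edges of order greater than $M$, so $\phi_i$ induces an equivariant map $V(U_i^M)\to V(U_{i+1}^M)$.
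Hence the spaces $\cD(U_i^M)$ decrease with $i$.

By Theorem~\ref{dunwoody}(2), applied to the action of $F/K_{T_i}$ on $U_i$, the tree $U_i^M$ has at most $M|S|$ orbits of edges.
So by Lemma~\ref{display}(3),
\[
\dim\cD(U_i^M)=a_i-\sum_{j=1}^{M|S|+1}\frac1{n_{ij}},
\]
where $a_i$ takes only finitely many values and $n_{ij}\in\{1,2,\dots,\infty\}$.
Along some subsequence, $a_i$ is constant and each $n_{ij}$ is non-decreasing in $i$, so that the dimension is non-decreasing.
It follows that the spaces $\cD(U_i^M)$ are all equal from some $i_0$ on.

Let $i\geq i_0$.
Every relation acts trivially on $U_l^M$ for large $l$, so all elements of $\cD(U_i^M)$ vanish on $N$.
By Lemma~\ref{display}(4), $U_i^M/N$ is a $\Gamma$-tree with finite edge stabilisers.
We claim that it is reduced.
If one of its edges has its ends in different orbits, then so does a corresponding edge $e=uv$ of $U_i$.
As $U_i$ is reduced and its stabilisers in $F/K_{T_i}$ embed in $\Gamma$, the group $\pi(F_e)$ is a proper subgroup of both $\pi(F_u)$ and $\pi(F_v)$.
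These two groups fix the ends of the edge, which proves the claim.
Because $\Gamma$ is one-ended, $U_i^M$ has no edge.
\end{proof}

\begin{thm}\label{robust}
If $\Gamma$ is one-ended and has no infinite locally finite subgroup, then $\Gamma$ is robust.
\end{thm}
\begin{proof}
Suppose not.
Enumerate $N$ as $w_1,w_2,\dots$ and let $R_1=\{w_1\}$.
Given $R_i$, apply Theorem~\ref{maximal} to a non-trivial pseudosplitting respecting $R_i$.
Call the resulting pseudosplitting $T_i$ and the resulting set $R_i'$, and let $R_{i+1}=R_i'\cup\{w_{i+1}\}$.
Then $T_1\succcurlyeq T_2\succcurlyeq\cdots$ is a sequence as above.

The paths of the edges of $U_i$ form an invariant subtree of the reduced tree $U_{i+1}$, so they cover it.
Hence for every edge $e'$ of $U_{i+1}$ there is an edge $e$ of $U_i$ with $F_e\leq F_{e'}$.
Each $U_i$ has a finite and positive number of orbits of edges.
By K\H{o}nig's infinity lemma, and after translating the edges one at a time, we find edges $e_i$ of $U_i$ with $F_{e_1}\leq F_{e_2}\leq\cdots$.
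The group $\bigcup_i\pi(F_{e_i})$ is locally finite, and by Lemma~\ref{orders} it is infinite, a contradiction.
\end{proof}

\subsection{Metric limits of pseudosplittings}

A second criterion for robustness comes from the rescaling argument of Bestvina \cite{Bestvina} and Paulin \cite{Paulin}.
By an \emph{arc stabiliser} we mean the pointwise stabiliser of a non-degenerate arc.

\begin{lem}\label{rtree}
If $\Gamma$ is not robust, then it acts isometrically on an $\mathbb{R}$-tree with amenable arc stabilisers and without a global fixed point.
\end{lem}
\begin{proof}
Choose non-trivial pseudosplittings $T_i$ such that every relation lies in $K_{T_i}$ for all large $i$, and give the edges of $\ol{T_i}$ length $1$.
Let $\lambda_i=\inf_x\max_{s\in S}\operatorname{dist}(x,sx)$, where $x$ runs through the points of $\ol{T_i}$.
An element moving $x$ by less than $1$ fixes every vertex nearest to $x$, so $\lambda_i\geq1$.
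Choose a base point that every generator moves by at most $2\lambda_i$, divide the metric by $\lambda_i$, and take the limit along a non-principal ultrafilter.
This gives an $\mathbb{R}$-tree with an isometric action of $F/N=\Gamma$ in which every point is moved by at least $1$ by some generator.

Let $x\neq y$ be points represented by $(x_i)$ and $(y_i)$, and let $H\leq F$ consist of the elements fixing both.
All asymptotics are along the ultrafilter.
An element of $H$ moves $x_i$ and $y_i$ by $o(\lambda_i)$.
So, apart from end segments of length $o(\lambda_i)$, it translates the segment $[x_i,y_i]$ along itself by $o(\lambda_i)$.
As translations commute, every element of $[H,H]$ fixes the middle third of $[x_i,y_i]$ for almost all $i$.
Thus any finitely many elements of $[H,H]$ fix a common edge of some $\ol{T_i}$ and generate a group with finite image in $\Gamma$.
So $\pi(H)$ has a locally finite commutator subgroup and is amenable.
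\end{proof}

\begin{cor}\label{free}
If $\Gamma$ has no non-abelian free subgroup, then it is robust or amenable.
\end{cor}
\begin{proof}
Suppose that $\Gamma$ is not robust and consider the action from Lemma~\ref{rtree}.
A finitely generated group acting on an $\mathbb{R}$-tree fixes a point, fixes an end, preserves a line or has a non-abelian free subgroup \cite{CM}.
So a subgroup $H$ of index at most $2$ fixes an end.
Every finitely generated subgroup of $[H,H]$ fixes a ray pointwise and is therefore amenable.
Hence $\Gamma$ is amenable.
\end{proof}

\section{Uniqueness of the infinite cluster}

In the first two subsections of this section we assume that $\Gamma$ is robust.

\subsection{Short walks linking the parts of a bond}

For $r\geq2$, let $\Gamma_r$ be the quotient of $F$ defined by those relations that are positive words of length at most $r$.
Its Cayley graph $G_r$ covers $G$; coverings of this kind are used to study local separations in \cite{DJKK}.
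As $S$ is symmetric, every relation holds in $\Gamma_r$ for all large $r$.
Let $R$ witness that $\Gamma$ is robust, and fix $r_0\geq2$ such that all elements of $R$ hold in $\Gamma_{r_0}$.

\begin{lem}\label{local}
Let $\rho\geq r_0$ be an integer, and let $A$ be a set of darts whose heads and tails all lie within distance $\rho$ of some vertex.
If $\langle A,W\rangle=0$ for all closed walks $W$ of length at most $4\rho$, then this holds for all closed walks.
\end{lem}
\begin{proof}
We may assume that the vertex is $1$.
Let $r=4\rho$, and let $Z$ and $\tilde Z$ be the balls of radius $\rho$ around $1$ in $G$ and $G_r$.
Distinct vertices of $G_r$ at distance at most $r$ have distinct images in $G$.
In particular $\tilde Z$ maps bijectively onto $Z$.

Let $d\colon F\to\mathbb{C}[\Gamma]$ be the cocycle with $d(s)(u)=\mathbf{1}_A(u,s)-\mathbf{1}_A(us,s^{-1})$.
If $W$ is the walk that starts at $u$ and is labelled by a positive word $w$, then $d(w)(u)=\langle A,W\rangle$.
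So we have to show that $d$ vanishes on $N$.
Each $d(s)$ is supported in $Z$.
Let $\tilde d(s)$ be its copy on $\tilde Z$, extended by zero.
This defines a cocycle $\tilde d\colon F\to\mathbb{C}[\Gamma_r]$, and summing over the fibres of $\Gamma_r\to\Gamma$ turns $\tilde d$ into $d$.

Let $w$ be a defining relation of $\Gamma_r$, and let $\tilde W$ be the closed walk in $G_r$ that it labels from some vertex $\tilde u$.
If $\tilde W$ avoids $\tilde Z$, then $\tilde d(w)(\tilde u)=0$.
Otherwise $\tilde W$ stays within distance $3\rho$ of $1$, so each of its vertices with image in $Z$ lies in $\tilde Z$.
In this case $\tilde d(w)(\tilde u)=\langle A,W\rangle=0$, where $W$ is the image of $\tilde W$.
Thus $\tilde d$ factors through $\Gamma_r$.

Let $T$ be the $\Gamma_r$-tree from Theorem~\ref{dunwoody}(1).
As an $F$-tree it is a pseudosplitting respecting $R$, so it is trivial.
A finitely generated group $H$ with at most one end has $H^1(H,\mathbb{C}[H])=0$, and hence has trivial first cohomology in every free $\mathbb{C}[H]$-module.
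So $\tilde d$, and with it $d$, is a coboundary on every vertex stabiliser $F_v$ of $T$.
In other words, every $F_v$ has a fixed point in the affine action $\varphi\mapsto g\cdot\varphi+d(g)$ of $F$ on $\mathbb{C}[\Gamma]$.

In this action a relation $w$ is the translation by $d(w)$, so it acts trivially as soon as it has a fixed point.
Hence $K_T$ acts trivially.
As $T$ is trivial, $F=F_vK_T$ for some $v$.
So $F$ has a fixed point, and $d$ vanishes on $N$.
\end{proof}

To replace the radius of $A$ by its size, we look for an isolated part of $A$.
Such arguments are familiar from error correction, see for example \cite{BH}.
Let $c=12r_0$, and call a finite set $A$ of darts \emph{detectable} if $\langle A,W\rangle\neq0$ for some closed walk $W$ of length at most $c|A|^4$.

\begin{lem}\label{detect}
Every finite non-empty proper subset $A$ of a bond is detectable.
\end{lem}
\begin{proof}
By the distance of two darts we mean that of their tails.
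Let $\rho_j=10^jr_0$, and let $n_j$ be the minimum, over all $e\in A$, of the number of elements of $A$ within distance $\rho_j$ of $e$.
If for every $e\in A$ some $e'\in A$ satisfies $2\rho_j<\operatorname{dist}(e,e')\leq9\rho_j$, then $n_{j+1}\geq2n_j$.
As $1\leq n_j\leq|A|$, there are $j\leq\log_2|A|$ and $e\in A$ for which no such $e'$ exists.

Let $A'$ consist of the elements of $A$ within distance $2\rho_j$ of $e$.
By Lemma~\ref{bond}, and Lemma~\ref{local} with $\rho=3\rho_j$, there is a closed walk $W$ of length at most $12\rho_j\leq c|A|^4$ with $\langle A',W\rangle\neq0$.
It passes through the tail of an element of $A'$, so it stays within distance $8\rho_j$ of the tail of $e$.
Thus it avoids the tails of all elements of $A\setminus A'$, and $\langle A,W\rangle=\langle A',W\rangle$.
\end{proof}

\subsection{Certificates}

Revealing $m$ darts of a bond one by one with Lemma~\ref{detect} would leave about $(m!)^4$ possibilities, which is too many.
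Instead we merge small sets in rounds, as in Bor\r{u}vka's spanning tree algorithm, so that long walks are needed only rarely.

For every detectable set $A$ and every $e\in A$, choose a walk witnessing that $A$ is detectable, and let $L(A,e)$ be the list of its steps and their reverses.
As $\Gamma$ acts freely on the pairs $(A,e)$, we can arrange that $L(gA,ge)=gL(A,e)$ for all $g\in\Gamma$.
If $|A|<2^{j+1}$, then the list has at most $\ell_j:=2c\cdot16^{j+1}$ entries.

\begin{defn}
Let $Q$ be a finite tree whose nodes are distinct darts and whose edges, called \emph{arrows}, each have a direction and a \emph{level} in $\{0,1,2,\dots\}$.
The \emph{$j$-blocks} of $Q$ are the node sets of the components left after deleting all arrows of level at least $j$.
We call $Q$ a \emph{certificate} if for every arrow of level $j$ from $e$ to $f$, the $j$-block $A$ containing $e$ has the following properties:
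\begin{itemize}
\item $A$ is detectable and $2^j\leq|A|<2^{j+1}$;
\item $f$ occurs in $L(A,e)$; and
\item no other arrow of level $j$ starts in $A$.
\end{itemize}
\end{defn}

\begin{lem}\label{count}
There is a constant $\gamma$ such that, for all $m$, every dart $e_0$ is a node of at most $\gamma^m$ certificates with $m$ nodes.
\end{lem}
\begin{proof}
For such a certificate we record an abstract plane tree isomorphic to it and rooted at $e_0$, the directions of the arrows, and the generator $s$ of each node $(g,s)$.
There are at most $(8|S|)^m$ possibilities for this.
We also record for every arrow from $e$ to $f$ a label $(j,t)$, where $j$ is its level and $t\leq\ell_j$ is a position of $f$ in $L(A,e)$.

This record determines the certificate.
Indeed, it determines every $0$-block up to translation.
If it determines the nodes of each $j$-block up to a common translation, then the label of an arrow of level $j$ determines the relative position of the two $j$-blocks it joins.
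So the same holds for the $(j+1)$-blocks, and eventually for the whole tree.
The translation is fixed by $e_0$.

Give the label $(j,t)$ the weight $1/(2^{j+1}\ell_j)$, and give a sequence of $m-1$ labels the product of their weights.
The weights of all labels add up to $1$, and hence so do those of all sequences.
A certificate has at most $m/2^j$ arrows of level $j$, so its sequence has weight at least $\gamma_0^{-m}$, where
\[
\log\gamma_0=\sum_{j\geq0}2^{-j}\log(2^{j+1}\ell_j)<\infty.
\]
Thus at most $\gamma_0^m$ sequences occur, and we can take $\gamma=8|S|\gamma_0$.
\end{proof}

\begin{lem}\label{exists}
Let $B$ be an infinite bond.
For every $j$ there is a forest $Q_j$ with node set $B$ each of whose components is a certificate with at least $2^j$ nodes and with all levels less than $j$.
\end{lem}
\begin{proof}
Let $Q_0$ have no arrows.
Given $Q_j$, call a component \emph{small} if it has fewer than $2^{j+1}$ nodes.
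For every small component, with node set $A$ say, choose $e\in A$.
By Lemmas~\ref{detect} and~\ref{bond}, $L(A,e)$ is defined and contains a dart $f\in B\setminus A$.
We let the component propose one such arrow from $e$ to $f$.

The proposed arrows form a loopless multigraph on the set of components.
It is locally finite, because components are finite and a component proposing an arrow to $f$ has a node within distance $\ell_j$ of $f$.
Choose a maximal matching of this multigraph, and add to it the arrow proposed by each unmatched small component.
By maximality the added arrows end in matched components.
So the chosen arrows form a forest of finite trees, each a matching edge with leaves attached, and this forest covers all small components.
Adding the chosen arrows to $Q_j$, with level $j$, gives $Q_{j+1}$.
\end{proof}

\subsection{The union bound}

\begin{thm}\label{general}
Let $\Gamma$ be one-ended and robust.
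Then there is $\varepsilon>0$ with the following property.
If edges of $G$ are closed at random in such a way that every finite set $E$ of edges is closed with probability at most $\varepsilon^{|E|}$, then almost surely there is at most one infinite cluster.
In particular, $p_u(G)<1$ for both bond and site percolation.
\end{thm}
\begin{proof}
Let $\varepsilon=1/(2\gamma)$.
Suppose that $C$ and $C'$ are distinct infinite clusters, and let $X$ be the vertex set of the component of $G-C$ containing $C'$.
Its complement is connected, so the darts leaving $X$ form a bond.
They all have their heads in $C$, so their edges are closed.
Both sides are infinite and $G$ has one end, so the bond is infinite.

Distinct darts of a bond belong to distinct edges.
So by Lemmas~\ref{exists} and~\ref{count}, for every $j$ the probability that a given dart lies in an infinite bond with closed edges is at most $\sum_{m\geq2^j}(\gamma\varepsilon)^m$.
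Hence it is $0$.
As there are countably many darts, the first statement follows.

Bond percolation satisfies the assumption if $1-p\leq\varepsilon$.
For site percolation, declare an edge closed if one of its ends is closed, which does not change the infinite clusters.
Every finite set $E$ of edges contains a matching of size at least $|E|/(2|S|)$, so the assumption holds if $2(1-p)\leq\varepsilon^{2|S|}$.
In both cases Theorem~\ref{perc} provides an infinite cluster for $p$ close to $1$.
\end{proof}

The generating set $S$ was arbitrary.
So together with Theorem~\ref{robust} we obtain our main result.

\begin{thm}\label{main}
Let $\Gamma$ be a finitely generated one-ended group that has no infinite locally finite subgroup.
Then every Cayley graph of $\Gamma$ with respect to a finite generating set has $p_u<1$, for both bond and site percolation.
\end{thm}

Using Lemma~\ref{rtree} and Corollary~\ref{free} instead, and Theorem~\ref{perc} if $\Gamma$ is amenable, gives the following version.

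\begin{thm}\label{mainfree}
Let $\Gamma$ be a finitely generated one-ended group.
Suppose that $\Gamma$ has no non-abelian free subgroup, or that every isometric action of $\Gamma$ on an $\mathbb{R}$-tree with amenable arc stabilisers has a global fixed point.
Then every Cayley graph of $\Gamma$ with respect to a finite generating set has $p_u<1$, for both bond and site percolation.
\end{thm}

\begin{rem}
Theorem~\ref{main} applies to every one-ended group whose finite subgroups have bounded order.
This includes the virtually torsion-free ones and so, by Selberg's lemma, those that are linear in characteristic $0$.
Theorem~\ref{mainfree} applies to all infinite finitely generated torsion groups, as these have one end.
\end{rem}

\section{Example of a group that is not robust}

The assumption on locally finite subgroups cannot be omitted from Theorem~\ref{robust}.
This is shown by the lamplighter group, which is also Tim\'ar's example of a group whose bonds fall into distant pieces \cite{Timar}.

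\begin{ex}
Let $\Gamma=(\mathbb{Z}/2)\wr\mathbb{Z}$ with its usual generators $a$ and $t$, and write $a_i=t^iat^{-i}$.
The group
\[
\Delta_n=\langle a,t\mid a^2,\ [a_0,a_1],\dots,[a_0,a_n]\rangle
\]
is an HNN extension of $\langle a_0,\dots,a_n\rangle\cong(\mathbb{Z}/2)^{n+1}$ over $\langle a_1,\dots,a_n\rangle$.
Its vertex group embeds in $\Gamma$, so its Bass--Serre tree $T_n$ is a non-trivial pseudosplitting of $\Gamma$ with $\ol{T_n}=T_n$.
Every finite set of relations is respected by $T_n$ for large $n$, so $\Gamma$ is not robust, although it has one end.
The first missing relation $[a_0,a_{n+1}]$ closes a line of $T_n$ up to a cycle of length $4$ in $T_n/N$, and the edge groups form an ascending chain as in the proof of Theorem~\ref{robust}.
As $\Gamma$ is amenable, it has $p_u<1$ nevertheless.
\end{ex}

\begin{thebibliography}{99}
\bibitem{BB} E.~Babson and I.~Benjamini. Cut sets and normed cohomology with applications to percolation. \emph{Proc. Amer. Math. Soc.} 127 (1999), 589--597.
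\bibitem{BS} I.~Benjamini and O.~Schramm. Percolation beyond $\mathbb{Z}^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1 (1996), 71--82.
\bibitem{Bestvina} M.~Bestvina. Degenerations of the hyperbolic space. \emph{Duke Math. J.} 56 (1988), 143--161.
\bibitem{BH} S.~Bravyi and J.~Haah. Quantum self-correction in the 3D cubic code model. \emph{Phys. Rev. Lett.} 111 (2013), 200501.
\bibitem{BK} R.~M. Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121 (1989), 501--505.
\bibitem{CW} B.~Clark and G.~Whittle. Tangles, trees, and flowers. \emph{J. Combin. Theory Ser. B} 103 (2013), 385--407.
\bibitem{CM} M.~Culler and J.~W. Morgan. Group actions on $\mathbb{R}$-trees. \emph{Proc. London Math. Soc.} 55 (1987), 571--604.
\bibitem{DD} W.~Dicks and M.~J. Dunwoody. \emph{Groups acting on graphs}. Cambridge University Press, 1989.
\bibitem{DJKK} R.~Diestel, R.~W. Jacobs, P.~Knappe and J.~Kurkofka. Canonical graph decompositions via coverings. arXiv:2207.04855.
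\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin. Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.} 169 (2020), 3539--3563.
\bibitem{Access} M.~J. Dunwoody. The accessibility of finitely presented groups. \emph{Invent. Math.} 81 (1985), 449--457.
\bibitem{Folding} M.~J. Dunwoody. Folding sequences. \emph{Geom. Topol. Monogr.} 1 (1998), 139--158.
\bibitem{EST} P.~Easo, F.~Severo and V.~Tassion. Counting minimal cutsets and $p_c<1$. arXiv:2412.04539.
\bibitem{EH} A.-K. Elm and H.~Heine. Flowers in graph-like spaces. arXiv:2312.13825.
\bibitem{GabLev} D.~Gaboriau and G.~Levitt. The rank of actions on $\mathbb{R}$-trees. \emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995), 549--570.
\bibitem{GL} V.~Guirardel and G.~Levitt. JSJ decompositions of groups. \emph{Ast\'erisque} 395 (2017).
\bibitem{Howson} A.~G. Howson. On the intersection of finitely generated free groups. \emph{J. London Math. Soc.} 29 (1954), 428--434.
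\bibitem{HP} T.~Hutchcroft and M.~Pan. Percolation at the uniqueness threshold via subgroup relativization. arXiv:2409.12283.
\bibitem{Linnell} P.~A. Linnell. On accessibility of groups. \emph{J. Pure Appl. Algebra} 30 (1983), 39--46.
\bibitem{Lueck} W.~L\"uck. \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.
\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on trees and networks}. Cambridge University Press, 2016.
\bibitem{LS} R.~Lyons and O.~Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27 (1999), 1809--1836.
\bibitem{Paulin} F.~Paulin. Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels. \emph{Invent. Math.} 94 (1988), 53--80.
\bibitem{Scott} G.~P. Scott. Finitely generated 3-manifold groups are finitely presented. \emph{J. London Math. Soc.} 6 (1973), 437--440.
\bibitem{Serre} J.-P. Serre. \emph{Trees}. Springer, 1980.
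\bibitem{Swarup} G.~A. Swarup. Delzant's variation on Scott complexity. arXiv:math/0401308.
\bibitem{Timar} \'A.~Tim\'ar. Cutsets in infinite graphs. \emph{Combin. Probab. Comput.} 16 (2007), 159--166.
\end{thebibliography}

\section{Appendix}

Here we derive Lemma~\ref{process} from Theorem~\ref{dunwoody}(3).
This amounts to the well-known equivalence of two definitions of accessibility.
The only issue is that the given trees need not be reduced.

\begin{proof}[Proof of Lemma~\ref{process}]
After inserting intermediate trees, every step of the sequence adds one orbit of edges, and infinitely many steps change the elliptic subgroups.
The first Betti numbers of the graphs $U_n/\Delta$ are non-decreasing and bounded by the number of generators of $\Delta$.
So after discarding an initial segment they are constant.
Then every step writes one vertex stabiliser $V$ as an amalgam $A*_CB$ with $C$ finite.
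The step changes the elliptic subgroups if and only if $A\neq C\neq B$, and in that case we call it \emph{proper}.

We construct reduced trees $W_n$ that have finite edge stabilisers and the same elliptic subgroups as $U_n$.
Let $W_0$ arise from $U_0$ by contracting compressible edges.
If a step is not proper, let $W_{n+1}=W_n$.
If it is proper, then $V$ is infinite, so it fixes a unique vertex in each of $U_n$ and $W_n$ and is the stabiliser of both.
Blow up the orbit of this vertex of $W_n$ with the Bass--Serre tree of $A*_CB$, and obtain $W_{n+1}$ by contracting compressible edges.
The new edges are not compressible.
As $W_n$ is reduced, the stabiliser of any edge that is contracted is conjugate to $A$ or $B$, and so has order greater than $|C|$.
We say that its orbit is \emph{replaced} by the new orbit.

Since replacement decreases the order of the stabiliser, every orbit leads by finitely many replacements to a \emph{permanent} orbit, one that is never contracted.
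Only orbits created earlier can lead to a given orbit, and infinitely many orbits are created.
Hence there are infinitely many permanent orbits.
Contracting in each $W_n$ all orbits that are not permanent gives a sequence as in Theorem~\ref{dunwoody}(3).
\end{proof}

\end{document}
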